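\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\spt}{{\rm spt\,}}
\newcommand{\ICV}{{\bf ICV}}
\def\kasten{\hfill$\Box$\par\medskip}

\title{Regularity of Curvature Minimizing Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study integral $m$-varifolds in $\R^n$ which minimize the $L^p$ norm of the second fundamental form, or a general elliptic curvature integral. For all $2\le m<n$ and all $p>1$, we prove that a minimizer is a smooth submanifold on an open dense subset of its support. Nothing is assumed about multiplicity or about approximation by smooth surfaces. The main tool is a deformation which makes a curvature varifold flat in a cube, at a cost controlled by a thin layer along the boundary of the cube. For the two-dimensional minimizers with orthogonal boundary found by Kuwert and M\"uller, we also show that the multivalued Gau{\ss} map is H\"older continuous everywhere, including the boundary and the contact set.
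\end{abstract}

\section{Introduction}

For an open set $U\subset\R^n$, $2\le m<n$ and $1<p<\infty$, let $\ICV^{m,p}(U)$ be the class of integral $m$-varifolds of finite mass in $U$ with weak second fundamental form $A\in L^p$, in the sense of Hutchinson \cite{Hut86a}. Writing $\mu$ for the weight measure, $\theta$ for the multiplicity and $P$ for the tangent plane, we consider energies
$$
{\cal F}(V)=\int F(x,P,A)\,d\mu,\qquad\mbox{for instance }F=|A|^p.
$$
Minimizers have been constructed under various side conditions by Hutchinson, Mantegazza \cite{Man96}, Mondino \cite{Mon14}, Kuwert and M\"uller \cite{KM22}, and Kuwert and Zhang \cite{KZ26}. Our question is whether such minimizers are surfaces in the classical sense. For $p<m$ the class itself offers no help: it contains sums of spheres with dense centers and radii satisfying $\sum r_i^{m-p}<\infty$.

We only need minimality with respect to the following competitors.

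\begin{definition}[Minimizers]
Let $V\in\ICV^{m,p}(U)$ and let $K$ be a compact subset of an open set $O\subset U$. Take the smallest subset of $\ICV^{m,p}(U)$ which contains $V$ and is stable under
\begin{itemize}
\item smooth isotopies supported in $K$,
\item limits of sequences with bounded mass and bounded $\int|A|^p\,d\mu$.
\end{itemize}
Its elements are called deformations of $V$ in $O$. We say that $V$ is minimizing if ${\cal F}(V)\le{\cal F}(V')$ for all its deformations $V'$ in $U$.
\end{definition}

Thus a solution of a problem with a boundary condition or an obstacle is minimizing away from the boundary and the obstacle. Let $BL$ denote the space of bilinear maps $\R^n\times\R^n\to\R^n$.

\begin{definition}[Elliptic Integrands]
A smooth function $F$ on $\R^n\times G(m,n)\times BL$ is elliptic of growth $p$ if, with constants locally uniform in $x$ and $A_0$,
\begin{gather}
|F|+|D_xF|+|D_PF|\le C(1+|A|^p),\label{F1}\\
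F(\cdot,A)-F(\cdot,A_0)-D_AF(\cdot,A_0)(A-A_0)\ge c\,(1+|A-A_0|)^{p-2}|A-A_0|^2.\label{F2}
\end{gather}
\end{definition}

Examples are $|A|^2$ and $(1+|A|^2)^{p/2}$. We also admit the degenerate integrand $|A|^p$, $p\ne2$. It is smooth away from the origin and satisfies (\ref{F2}) for $A_0\ne0$. We put ${\cal R}=BL\setminus\{0\}$ in this case, and ${\cal R}=BL$ in the elliptic case. A point of $\spt\mu$ is called regular if near this point $V$ is a constant multiple of a smooth embedded submanifold. Otherwise it is called singular.

\begin{theorem}[Dense Regularity]\label{thmdense}
Let $F=|A|^p$, or let $F$ be elliptic of growth $p$. If $V\in\ICV^{m,p}(U)$ is minimizing, then its regular points form an open dense subset of $\spt\mu$.

If $F$ is elliptic, the singular points of lower density less than $2$ form an ${\cal H}^m$-null set. For $F=|A|^2$ they form an ${\cal H}^{m-2}$-null set.
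\end{theorem}

Singular points do occur, as any finite sum of planes minimizes $\int|A|^p\,d\mu$. The theorem rests on the following criterion.

\begin{theorem}[Small Excess]\label{thmexcess}
Let $F$ be as in Theorem \ref{thmdense}, let $Q\in\N$, and let ${\cal K}\subset\R^n\times{\cal R}$ be compact. There exist $\ve,c>0$ with the following property. Suppose that $V$ is minimizing in $B_r(a)$, where $r\le\ve$ and $(a,A_0)\in{\cal K}$, and that
$$
\theta\ge Q\ \mbox{ a.e.},\qquad
\frac{\mu(B_r(a))}{\omega_mr^m}\le Q+\frac18,\qquad
\frac1{r^m}\int_{B_r(a)}|A-A_0|^p\,d\mu\le\ve.
$$
Then all points of $\spt\mu\cap B_{cr}(a)$ are regular.
\end{theorem}

For $m=p=2$ we obtain information at every point, whatever its density. Let $\Omega\subset\R^n$ be a bounded $C^3$ domain, and let $\ICV^2_\perp(\Omega)$ be the class of integral curvature $2$-varifolds in $\overline\Omega$ with orthogonal boundary, see Section 5. By Theorem 5 of \cite{KM22}, the energy $\int|A|^2\,d\mu$ attains its minimum among the nonzero elements of this class.

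\begin{theorem}[Regularity up to the Boundary]\label{thmboundary}
For any such minimizer $V$ there are $\alpha>0$ and $C<\infty$ such that the following holds.
\begin{itemize}
\item[{\rm(1)}] For all $x\in\overline\Omega$ and $r>0$ we have $\int_{B_r(x)}|A|^2\,d\mu\le Cr^{2\alpha}$, and the tangent planes of $V$ in $B_r(x)$ lie in at most $C$ balls of radius $Cr^\alpha$ in $G(2,n)$.
\item[{\rm(2)}] $V$ is real analytic on an open dense subset of $\Omega\cap\spt\mu$. If a tangent cone at $x\in\Omega$ contains no plane with multiplicity two or more, then near $x$ the varifold is a finite sum of embedded, real analytic Willmore surfaces.
\end{itemize}
\end{theorem}

Earlier regularity results for curvature varifolds mainly concern $p\ge m$. For $p>m$, every element of $\ICV^{m,p}$ is locally a sum of multivalued $C^{1,\alpha}$ graphs. This is due to Hutchinson \cite{Hut86b}, with a corrected proof by Aiex \cite{Aie24}. Mondino \cite{Mon14} asked about higher regularity of minimizers in that range. Moser \cite{Mos01} treated minimizers of $\int|A|^2$ which are Lipschitz graphs of codimension one. For $m=p=2$, Simon \cite{Sim93} proved regularity for limits of minimizing sequences of smooth surfaces, and Bi and Zhou \cite{BZ22} parametrized integral varifolds conformally near points of density one. Together with Rivi\`ere's theory \cite{Riv14}, the latter result covers Theorem \ref{thmdense} for $m=2$ and $F=|A|^2$. It does not apply at the multiple points and boundary points in Theorem \ref{thmboundary}.

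We follow the blowup scheme of Almgren \cite{Alm68} and Evans \cite{Eva86}. The difficulty is to find competitors. A piece of $V$ cannot simply be removed, since this creates boundary. Projecting it to a plane creates folds with uncontrolled energy. Moreover, the set where $V$ is far from a graph may be dense, and it may carry most of the energy. Section 3 overcomes this by a flattening theorem, which plays the role of Luckhaus' lemma \cite{Luc88} for harmonic maps. Its proof adapts the opening and shrinking constructions for Sobolev maps \cite{Bet91,BL01,BPV15}. The transversality needed for varifolds is obtained by averaging, in the spirit of Federer and Fleming \cite{FF60}. Theorems \ref{thmdense} and \ref{thmexcess} are proved in Section 4, and Theorem \ref{thmboundary} in Section 5.

We do not prove that the full singular set has $\mu$-measure zero. At points of higher multiplicity this leads to a unique continuation problem for multivalued solutions of fourth order systems, which we leave open.

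\section{Preliminaries}

Planes are identified with the orthogonal projections onto them. Objects belonging to a varifold $V'$ or $V_i$ carry the same prime or index. An integral varifold has weak curvature $B$ if
\begin{equation}\label{hut}
\int\big(D_P\phi\cdot B+\langle{\rm tr\,}B,\phi\rangle+\langle D_x\phi,P\rangle\big)\,dV=0
\quad\mbox{for all }\phi\in C^1_c(U\times\R^{n\times n},\R^n).
\end{equation}
Here $B(v,\cdot)$ stands for the derivative of $P$ in direction $Pv$. We put $A(v,w)=P^\perp B(Pv,Pw)$ and $H={\rm tr\,}A$. The following facts are known.

\begin{itemize}
\item[(A)] Up to a null set, $V$ is carried by countably many $C^2$ submanifolds, on which $P$, $B$ and $A$ agree a.e.\ with the classical quantities (\cite{Men13} and \cite[Theorem 5.4]{Man96}). In particular $A$ is symmetric and $|B|^2=2|A|^2$.
\item[(B)] A sequence in $\ICV^{m,p}(U)$ with bounded mass and bounded $\int|A|^p\,d\mu$ subconverges to an element of this class. A bound $\theta\ge Q$ is preserved. Integrals of nonnegative continuous functions $f(x,P,A)$, convex and superlinear in $A$, are lower semicontinuous \cite{All72,Hut86a}.
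\item[(C)] If $A=0$ in a ball, then $V$ is there a locally finite sum of affine planes with integer multiplicities (\cite{Hut86b}, see also \cite[Section 3]{KM22}).
\end{itemize}

For a function $f=f(x,P)$, let $\nabla f$ be the tangential gradient given by the chain rule. Taking $\phi=fX$ with $X\in C^1_c(U,\R^n)$ yields
\begin{equation}\label{div}
\int\big(f\,{\rm div}_PX+\langle\nabla f+fH,X\rangle\big)\,d\mu=0.
\end{equation}
As in \cite[\S17, \S18]{Sim84}, this implies for $f\ge0$, $s<R$ and $B_R(y)\subset U$ that
\begin{equation}\label{mono}
\frac1{s^m}\int_{B_s(y)}f\,d\mu\le\frac1{R^m}\int_{B_R(y)}f\,d\mu
+\int_s^R\frac1{t^m}\int_{B_t(y)}(|\nabla f|+f|H|)\,d\mu\,dt.
\end{equation}
For a.e.\ $y$ the left hand side tends to $\omega_m\theta(y)f(y,P(y))$ as $s\to0$. Lipschitz functions are treated by approximation.

Next assume that $V'=V$ outside a compact subset of $O\subset B_R(a)$. We use (\ref{div}) for both varifolds, with $X=x-a$ near that subset, and subtract. For Lipschitz $f=f(P)$ this gives
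\begin{equation}\label{same}
\Big|\int_Of\,d\mu'-\int_Of\,d\mu\Big|\le C_fR\,\Big(\int_O|A|\,d\mu+\int_O|A'|\,d\mu'\Big).
\end{equation}

Curvature will be measured by the convex functions
$$
\Phi_\kappa(t)=(\kappa^2+t^2)^{p/2}-\kappa^p,\qquad0\le\kappa\le1.
$$
With $p_-=\min(p,2)$ and $p_+=\max(p,2)$ we have, for $s\ge1$ and $r,\delta>0$,
\begin{equation}\label{phi}
\begin{gathered}
s^{p_-}\Phi_\kappa(t)\le\Phi_\kappa(st)\le s^{p_+}\Phi_\kappa(t),\qquad
\Phi_{r\kappa}(rt)=r^p\Phi_\kappa(t),\\
t^p\le\Phi_\kappa(t)+\kappa^p,\qquad t\le\delta+C_\delta\Phi_\kappa(t).
\end{gathered}
\end{equation}
All constants below are independent of $\kappa$. By (\ref{same}) with $f=1$, a bound for $\int\Phi_\kappa(|A'|)\,d\mu'$ controls the mass of a deformation $V'$.

The first lemma is a variant of an argument in \cite{Hut86b}.

\begin{lemma}[pointwise bounds]\label{lemmorrey}
Let $B_{2R}(a)\subset U$, $\mu(B_{2R}(a))\le\Lambda R^m$, $0<\delta\le\Lambda$ and $\alpha>0$. Consider the points $y\in B_R(a)$ such that
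\begin{equation}\label{morrey}
s^{p-m}\int_{B_s(y)}|A|^p\,d\mu\le\delta^p(s/R)^{\alpha p}\quad\mbox{for all }s\le R.
\end{equation}
For a.e.\ such $y$, all $s\le R$ and all Lipschitz $f$ with $0\le f\le1$,
\begin{equation}\label{point}
\omega_mf(y,P(y))\le\frac1{s^m}\int_{B_s(y)}f\,d\mu+Cs\,{\rm Lip}_xf+C\delta(s/R)^\alpha(1+{\rm Lip}_Pf).
\end{equation}
If (\ref{morrey}) holds for all $y\in B_s(a)$, where $s\le R/2$, then the tangent planes in $B_s(a)$ lie in at most $C$ balls of radius $C\delta(s/R)^\alpha$. Here $C=C(n,p,\alpha,\Lambda)$.
\end{lemma}

{\em Proof. }Let $D=\sup_{s\le t\le R}t^{-m}\mu(B_t(y))$. H\"older's inequality and (\ref{mono}) with $f=1$ give $D\le\Lambda+CD^{1-1/p}$. Hence $D\le C$ and
$$
t^{-m}\int_{B_t(y)}|A|\,d\mu\le C\delta\,t^{-1}(t/R)^\alpha.
$$
Now (\ref{point}) follows from (\ref{mono}).

Put $d=C'\delta(s/R)^\alpha$ with $C'$ large; we may assume $d\le1$. Let $y_i\in B_s(a)$ be points satisfying (\ref{point}) whose tangent planes have mutual distance at least $d$. The functions $f_i=(1-2|P-P(y_i)|/d)^+$ satisfy $\sum f_i\le1$, while (\ref{point}) gives $\int_{B_{2s}(a)}f_i\,d\mu\ge\omega_ms^m/2$. So there are at most $C$ such points. \kasten

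We also need a Poincar\'e inequality of the type found in \cite{Hut90,Men16}. Fix $\eta=\eta(m)\in(0,\frac12)$ with $\frac23(1-\eta)^{-m}\le\frac34$.

\begin{lemma}[Poincar\'e inequality]\label{lempoincare}
Let $B_R(a)\subset U$, $\mu(B_R(a))\le\Lambda R^m$ and $\theta\ge Q$ a.e. Let $g(x,P)\le\Lambda$ be of class $C^1$ with $\mu(B_R(a)\cap\{g>0\})\le\frac23Q\omega_mR^m$. Then, for $\Phi=\Phi_\kappa$ and $C=C(n,p,\Lambda)$,
$$
\int_{B_{\eta R}(a)}\Phi(g^+)\,d\mu\le C\int_{B_R(a)}\Phi(R|\nabla g|+R|H|)\,d\mu.
$$
\end{lemma}

{\em Proof. }For $t=2^{-i}\Lambda$, $i\ge1$, put $g_t=R(|\nabla g|\,1_{\{t<g<2t\}}+t|H|)$. We claim that a.e.\ $y\in B_{\eta R}(a)$ with $g\ge2t$ is the center of a ball, of radius at most $(1-\eta)R$, on which the mean of $g_t$ is at least $ct$.

Otherwise all the corresponding means of $|H|$ are less than $c/R$, and (\ref{mono}) gives $\mu(B_s(y))\le Cs^m$. Let $\psi$ increase from $0$ to $1$ on $[1,2]$. Then (\ref{mono}) with $f=\psi(g/t)$ yields $Q\omega_m\le\frac34Q\omega_m+Cc$, which is false for small $c$.

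By Jensen's inequality and the Besicovitch covering theorem,
$$
\Phi(t)\,\mu(B_{\eta R}(a)\cap\{g\ge2t\})\le C\int_{B_R(a)}\Phi(g_t)\,d\mu.
$$
We sum over $t$ and use $\sum\Phi(g_t)\le\Phi(\sum g_t)$. \kasten

Two cases will be used. If $\mu(B_R(a))\le\frac43Q\omega_mR^m$ and $|g|\le C$, we apply the lemma to $\pm(g-\lambda)$ for a median $\lambda$. By Jensen's inequality $\lambda$ may then be replaced by the mean $\bar g$ over $B_{\eta R}(a)$, so
\begin{equation}\label{poinc}
\int_{B_{\eta R}(a)}\Phi(|g-\bar g|)\,d\mu\le C\int_{B_R(a)}\Phi(R|\nabla g|+R|H|)\,d\mu.
\end{equation}
If $\mu(B_R(a))\le\frac23Q\omega_mR^m$, then $g=1$ gives
\begin{equation}\label{empty}
\mu(B_{\eta R}(a))\le C\int_{B_R(a)}\Phi(R|H|)\,d\mu.
\end{equation}

\section{Flattening by Deformations}

In this section $T=\R^m\times\{0\}$ and $I_s=(-s,s)^n$. We put
$$
h=|P-T|+\min(|T^\perp x|,1),\qquad e=|A|+h.
$$
A varifold is called flat on an open set if its support meets that set only in $T$. By (A) we have $e=0$ a.e.\ on $T$.

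\begin{theorem}[Flattening]\label{thmflat}
There is a constant $C=C(n,p)$ with the following property. For any odd $N\ge3$ and any $\Lambda$ there exists $\ve>0$ such that, if $V\in\ICV^{m,p}(I_{N+1})$ satisfies
$$
{\bf M}(V)\le\Lambda,\qquad\kappa+\int\Phi_\kappa(e)\,d\mu\le\ve,
$$
then $V$ has a deformation $V'$ which is flat on $I_N$ and satisfies
$$
\int_{I_{N+1}}\Phi_\kappa(e')\,d\mu'\le C\int_{U_N}\Phi_\kappa(e)\,d\mu,
\qquad\mbox{where }U_N=I_{N+1}\setminus\overline{I_{N-1}}.
$$
\end{theorem}

It is essential that $C$ does not depend on $N$.

\medskip
{\em Proof. }Write $\Phi=\Phi_\kappa$. We modify $V$ in at most $C(n)$ rounds, each of which multiplies $\int_{U_N}\Phi(e)\,d\mu$ by at most $C(n,p)$. The result of a round is again called $V$. All diffeomorphisms used map $T$ onto itself. By (\ref{same}) and (\ref{phi}), a bound for $\int\Phi(e)\,d\mu$ allows passing to limits. At every stage the mass is at most $C(N,\Lambda)$, and $\int e^p\,d\mu$ is as small as we wish. The transformation rules are in Appendix A, and $J$ denotes the Jacobian on $P$.

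\medskip
{\bf Step 1: }{\em Compression.} Let $\chi=\chi_1(Tx)\chi_2(|T^\perp x|)$ be a cutoff function, where $\chi_2$ is nonincreasing, equal to $1$ on $[0,\frac12]$ and zero on $[1,\infty)$. For $0<\tau\le1$ consider the diffeomorphism
\begin{equation}\label{compress}
\Psi(x)=Tx+\big(1-(1-\tau)\chi(x)\big)T^\perp x.
\end{equation}
Assume $h\le\frac12$ a.e.\ on $\spt\chi$. For unit vectors $v,w\in P$ we then have
$$
\tfrac12\le|D\Psi\,v|\le C,\qquad|T^\perp D\Psi\,v|+|D^2\Psi(v,w)|\le Ch,
$$
where $C$ depends on $\|\chi\|_{C^2}$. By (\ref{forward}), $e'\le Ce$ and $J\le C$ uniformly in $\tau$. As $\tau\to0$, the part of $V$ where $\chi=1$ is moved into $T$.

This settles the case $p>m$. Indeed (\ref{morrey}) then holds with $\alpha=1-m/p$ and small $\delta$. We use (\ref{point}) with $f=\min(h,1)$, choosing first $s$ and then $\ve$ small, and get $h\le\frac12$ a.e.\ in $I_{N+1/2}$. Then we compress with $\chi_1=1$ on $T\cap I_N$. From now on $p\le m$. We fix the integer $k$ with
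$$
k<p\le k+1,\qquad\mbox{so that }1\le k\le m-1\mbox{ and }p_+\le k+1.
$$

{\bf Step 2: }{\em The grid.} A cell is a closed face, of any dimension, of a cube $[-1,1]^n+2i$, $i\in{\mathbb Z}^n$, which is contained in $\partial I_N$. For a $d$-dimensional cell $S$ we use coordinates $(y,z)\in\R^d\times\R^{n-d}$ in which $S=[-1,1]^d\times\{0\}$. There are two possibilities:
\begin{itemize}
\item $S$ has distance at least $1$ from $T$. Then $h\ge\frac12$ near $S$.
\item $S$ meets $T$. Then its center lies in $T$, and all $z$-directions belong to $T$.
\end{itemize}
We make $V$ flat near the cells of dimension $d=n-m+j$, for $j=k,\dots,m-1$ in this order. A round treats a family of cells which differ by translations in $4{\mathbb Z}^n$. These have disjoint neighborhoods in $U_N$, so it suffices to describe the construction for one cell. The number $\rho>0$ below depends only on $n$ and on the round. It is chosen small compared with the width of the flat neighborhoods already obtained.

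\medskip
{\bf Step 3: }{\em Opening the cells with $j=k$.} Let $S_\rho=(-1-\rho,1+\rho)^d\times B_\rho$. Choose a cutoff function $\chi(y,|z|)$, nonincreasing in $|z|$, equal to $1$ on $S_\rho$ and supported in $S_{2\rho}$. Choose $\tilde\chi$ equal to $1$ on $S_{2\rho}$ and supported in $S_{3\rho}$. For $a\in\R^{n-d}$ and linear $L:\R^d\to\R^{n-d}$ define
$$
\pi(y,z)=\big(1-(1-\tau)\chi\big)z,\qquad
\Theta(y,z)=\big(y,z+\tilde\chi\,(a+Ly)\big),
$$
and $\Pi(y,z)=\Theta(y,\pi(y,z))$. We restrict to $|a|,|L|\le c(\rho)$, so that $\Theta$ is close to the identity in $C^1$. Then $\Pi$ is a diffeomorphism, bounded in $C^2$ uniformly in $\tau$. Let $V'=(\Pi^{-1})_\sharp V$, and let $M=D\Pi$ and $\sigma$ be as in (\ref{backward}).

We claim that $e'\le C\sigma^{-1}e$. If $S$ misses $T$, this is clear from (\ref{backward}). Otherwise $T^\perp\Pi(x)=T^\perp x$. This gives $|P^\perp D^2\Pi|\le Ch$, and $|T^\perp v|=|T^\perp Mv|\le Ch|v|$ for $v\in P'$. The claim follows again. Therefore
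\begin{equation}\label{open}
\Phi(e')\,J\le C\sigma^{1-p_+}|\det M|^{-1}\,\Phi(e).
\end{equation}

We fix $(x,P)$ and average over $(a,L)$. If $x'=\Pi^{-1}(x)\notin S_{2\rho}$, the factor in (\ref{open}) is bounded. If $x'=(y,z')\in S_{2\rho}$, then
$$
x=(y,\pi(y,z')+a+Ly),\qquad\det M=\det D_z\pi,\qquad\sigma\ge\sigma_P(L+D_y\pi),
$$
with $\sigma_P$ as in Appendix B. For fixed $L$ we replace the variable $a$ by $z'$, which cancels the determinant. Since $p_+-1<k+1$, Lemma \ref{lemtransversal} gives
$$
\iint\frac{\sigma^{1-p_+}}{|\det M|}\,da\,dL
\le C+\int_{B_{2\rho}}\int\sigma_P\big(L+D_y\pi(y,z')\big)^{1-p_+}dL\,dz'\le C.
$$

Next let $\nu_L$ be the image of the measure $\sigma_P(L)^{1-p}|A|^p\mu\llcorner S_{3\rho}$ under the map $(y,z)\mapsto z-Ly\in\R^{m-k}$. Its total mass has average at most $C\int|A|^p\,d\mu$, again by Lemma \ref{lemtransversal}. We now use Fatou's lemma, Chebyshev's inequality and Lebesgue's differentiation theorem. They allow us to fix $(a,L)$ and a sequence $\tau\to0$ such that
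$$
\lim\int_{S_{3\rho}}\Phi(e')\,d\mu'\le C\int_{S_{3\rho}}\Phi(e)\,d\mu,\qquad
\lim\frac{\nu_L(a+\tau E)}{\tau^{m-k}}\le C|E|\int|A|^p\,d\mu
$$
for every ball $E\subset\R^{m-k}$. Let $V''$ be a limit of the $V'$.

On $S_\rho$ the map $\Pi(y,z)=(y,\tau z+a+Ly)$ is affine, so $|A'|^pJ\le C\tau^{k-m}\sigma_P(L)^{1-p}|A|^p$. We conclude that
$$
\int_{B_s(x)}|A''|^p\,d\mu''\le Cs^{m-k}\int|A|^p\,d\mu\quad\mbox{whenever }B_s(x)\subset S_\rho.
$$
This is (\ref{morrey}) with $\alpha=1-k/p>0$ and small $\delta$. As in Step 1 we obtain $h''\le\rho$ a.e.\ in $S_{\rho/2}$. If $S$ misses $T$, this means that $V''$ vanishes there. Otherwise we compress, with $\chi_1=1$ on $T\cap S_{\rho/4}$ and $\chi$ supported in $S_{\rho/2}$. In both cases the result is flat on $S_{\rho/4}$. Points of the support have moved by at most $C\rho$, so the earlier flat neighborhoods keep at least half of their width.

\medskip
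{\bf Step 4: }{\em Shrinking in the cells with $j>k$.} We may assume that $V$ is flat within distance $4\rho$ of all cells treated before. These include the faces of $S$. Put
$$
O=(-1+\rho,1-\rho)^d\times B_\rho,\qquad O'=(-1+2\rho,1-2\rho)^d\times B_{\rho/2}.
$$
We change $V$ only in $O$, which has distance at least $\rho$ from the other cells of dimension at most $d$. All points of $(O\cap\spt\mu)\setminus T$ satisfy $|y|_\infty\le1-3\rho$.

First we apply $\Theta^{-1}$, where now $a=0$ and $\tilde\chi$ is supported in $O$ with $\tilde\chi=1$ on $O'$. As in Step 3 we have $e'\le Ce$, and in $O'$ we have $\sigma_{P'}(0)\ge c\,\sigma_P(L)$. Since $p_+<j+1$, Lemma \ref{lemtransversal} provides an $L$ with
\begin{equation}\label{shear}
\int_{O'}\sigma_{P'}(0)^{-p_+}\Phi(e')\,d\mu'\le C\int_O\Phi(e)\,d\mu.
\end{equation}
We rename this varifold $V$.

Let $\varphi_s$ be the flow of the field $-\zeta(y)y$, where $\zeta=1$ for $|y|_\infty\le1-3\rho$ and $\spt\zeta\subset(-1+2\rho,1-2\rho)^d$. Let $\lambda(z)=1-(1-\tau)\chi(z)$, for a cutoff function $\chi$ equal to $1$ on $B_{\rho/4}$ and supported in $B_{\rho/2}$. We apply
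$$
\Psi(y,z)=\big(\varphi_{-\log\lambda(z)}(y),z\big).
$$
The part of $V$ in $T$ stays in $T$ and contributes nothing. On the remaining part in $O'$ we have $\Psi(y,z)=(\lambda y,z)$. There $D\Psi$ is a bounded matrix times ${\rm diag}(\lambda\,{\rm Id}_d,{\rm Id}_{m-j})$, so $J\le C\lambda^j$. The inverse $\Pi(y',z)=(y'/\lambda,z)$ is evaluated where $|y'|\le C\lambda$, hence
$$
|M|\le C\lambda^{-1},\qquad|D^2\Pi|\le C\lambda^{-2},\qquad\sigma\ge\lambda^{-1}\sigma_P(0).
$$
If $S$ meets $T$, then $T^\perp\Pi(x')=\lambda^{-1}T^\perp x'$. Differentiating once gives, for $v\in P'$,
$$
|T^\perp v|\le\lambda|T^\perp Mv|+C|T^\perp x|\,|v|\le Ch|v|.
$$
Differentiating twice then gives $|T^\perp D^2\Pi(v,w)|\le C\lambda^{-2}h$ for unit vectors $v,w\in P'$. Thus $h'\le Ch$ and $|P^\perp D^2\Pi(v,w)|\le C\lambda^{-2}h$. These two bounds are trivial if $S$ misses $T$. By (\ref{backward}) we get $e'\le C(\lambda\sigma_P(0))^{-1}e$, and so
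$$
\Phi(e')\,J\le C\lambda^{j-p_+}\sigma_P(0)^{-p_+}\Phi(e).
$$
As $j\ge p_+$, inequality (\ref{shear}) bounds the integral uniformly in $\tau$. The mass outside $T$ in $O\cap\{|z|<\rho/4\}$ is $O(\tau^j)$. Hence a limit for $\tau\to0$ is flat within distance $\rho/4$ of $S$.

\medskip
{\bf Step 5: }{\em The interior.} Now $V$ is flat near $\partial I_N$. We apply the flow of $-\zeta(x)x$, where $\zeta\in C_c^\infty(I_N)$ equals $1$ on a concentric cube containing $(I_N\cap\spt\mu)\setminus T$. On this set the flow is a dilation by a factor $\tau\to0$, and $\Phi(e')J\le\tau^{m-p_+}\Phi(e)\le\Phi(e)$. A limit is flat on $I_N$ and unchanged outside. \kasten

\section{Decay and Interior Regularity}

Theorem \ref{thmflat} allows us to replace weak convergence of the normalized curvatures by strong convergence. Functions on $T$ are extended constantly along $T^\perp$.

\begin{proposition}[replacement]\label{propreplace}
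Let $V_i\in\ICV^{m,p}(B_1)$ with $\theta_i\ge Q$ converge to the plane $T$ with multiplicity $Q$, or to zero. Let $\kappa_i\to0$, $0<\delta_i\to0$, $\Phi_i=\Phi_{\kappa_i}$, and assume
$$
\int\Phi_i(|A_i|)\,d\mu_i\le C_0\,\Phi_i(\delta_i).
$$
Put $\eta_0=\eta^2/4$. Then for a subsequence the following holds.
\begin{itemize}
\item[{\rm(1)}] $\delta_i^{-1}A_i\,\mu_i\to Q\,D^2u\;{\cal H}^m\llcorner T$ in $B_{\eta_0}$, where $u\in W^{2,1}(T\cap B_{\eta_0},T^\perp)$ and $\|D^2u\|_{L^1}\le C(n,p,Q,C_0)$. If $V_i\to0$, then $u=0$.
\item[{\rm(2)}] If $u$ is smooth and $3\sqrt n\,s<\eta_0$, there are open sets $B_s\subset O_i\subset B_{3\sqrt ns}$ and deformations $V_i'$ of $V_i$ in $O_i$ with
$$
\int_{O_i}\Phi_i(|A_i'-\delta_iD^2u|)\,d\mu_i'=o(\Phi_i(\delta_i)).
$$
\end{itemize}
\end{proposition}

{\em Proof. }We mostly omit the index $i$. Suppose the limit is nonzero. Apply (\ref{poinc}) with $R=\frac12$ to the entries of $P$, and let $T_i$ be a plane nearest to the mean $\bar P$. Then $|P-T_i|\le2|P-\bar P|$. Next apply (\ref{poinc}) with $R=\eta/2$ to $T_i^\perp x$. After rigid motions which tend to the identity, and therefore do not affect the claims, we obtain
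\begin{equation}\label{ebound}
\int_{B_{\eta_0}}\Phi(e)\,d\mu\le C\Phi(\delta).
\end{equation}
If the limit is zero, (\ref{ebound}) follows from (\ref{empty}).

By (\ref{phi}), $e/\delta$ is bounded in $L^{p_-}(\mu)$. This proves (1) when the limit is zero. Otherwise the measures
$$
\delta^{-1}T^\perp x\,\mu,\qquad\delta^{-1}(P-T)\,\mu,\qquad\delta^{-1}A\,\mu
$$
subconverge to measures with $L^{p_-}$ densities $u,Y,Z$ relative to $Q{\cal H}^m\llcorner T$. Since $h$ is bounded and tends to zero in measure, we have $\delta^{-1}\int he\,d\mu\to0$. Use (\ref{div}) with $X=\varphi v$, first for $f=T^\perp x$ and then for $f=T^\perp Pw$, where $v,w\in T$. In the limit we get
$$
\partial_vu=T^\perp Yv,\qquad\partial_v\partial_wu=Z(v,w).
$$
Moreover $P-T=T^\perp PT+TPT^\perp+O(h^2)$ and $A=T^\perp A(T\cdot,T\cdot)+O(he)$. Hence $Y=Du+Du^*$ and $Z=D^2u$, which proves (1).

For (2), let $\tilde V$ be the image of $V$ under $x\mapsto x-\delta u(x)$. By (\ref{forward}) we have on compact subsets of $B_{\eta_0}$
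$$
\tilde A=A-\delta D^2u+O(\delta e+\delta^2),\qquad
\tilde P=P-\delta(Du+Du^*)+O(\delta h+\delta^2).
$$
Thus $\tilde V$ satisfies (\ref{ebound}) locally. Also $\delta^{-1}g\,\tilde\mu\to0$ for each component $g$ of $\tilde P-T$ or of $T^\perp x$. We claim that
\begin{equation}\label{strong}
\int_K\Phi(\tilde h)\,d\tilde\mu=o(\Phi(\delta))\quad\mbox{for compact }K\subset B_{\eta_0}.
\end{equation}
Fix a small $R$. Cover the points of $K$ within distance $\eta R/2$ of $T$ by balls $B_{\eta R}(a)$ with $a\in T$. Cover the other points by balls $B_{\eta R'}(a)$ centered at such points, where $R'=\eta R/4$. We arrange that the balls enlarged by the factor $1/\eta$ have bounded overlap. On a ball of the first kind we use (\ref{poinc}), noting $\bar g=o(\delta)$. On a ball of the second kind we use (\ref{empty}). If $V_i\to0$ we use (\ref{empty}) throughout. Since $\Phi(Rt)\le R\Phi(t)$, the integral in (\ref{strong}) is at most $(CR+o(1))\Phi(\delta)$. This proves the claim.

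Now fix a small $\ell>0$. There are at least $s/(4\ell)$ odd numbers $N$ with $\frac32s\le(N+1)\ell\le\frac52s$, and the layers $\ell U_N$ are disjoint. One of them satisfies
$$
\int_{\ell U_N}\Phi(|\tilde A|)\,d\tilde\mu\le C\frac\ell s\,\Phi(\delta).
$$
After dilation by $1/\ell$, the quantity $e$ lies between $\ell\tilde e$ and $\ell(|\tilde A|+\ell^{-2}\tilde h)$. For large $i$, Theorem \ref{thmflat} applies with $\kappa$ replaced by $\ell\kappa$. Scaling back and using (\ref{strong}), we get a deformation $\tilde V'$ in $\ell I_{N+1}$ with
$$
\int_{\ell I_{N+1}}\Phi(\tilde e')\,d\tilde\mu'
\le C\int_{\ell U_N}\Phi(|\tilde A|+\ell^{-2}\tilde h)\,d\tilde\mu
\le\Big(C\frac\ell s+o(1)\Big)\Phi(\delta).
$$
Here $C$ is independent of $\ell$, so we may let $\ell=\ell_i\to0$ slowly. Finally let $V'$ be the image of $\tilde V'$ under $x\mapsto x+\delta u(x)$. Then $|A'-\delta D^2u|\le C(\tilde e'+\delta^2)$, and (2) follows. \kasten

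Put $\gamma=1-1/p$. For $\Phi=\Phi_1$ we define the excess
$$
E(y,r,A_0)=\frac1{r^m}\int_{B_r(y)}\Phi(|A-A_0|)\,d\mu+r^{\gamma/2}.
$$

\begin{lemma}[decay]\label{lemdecay}
Let $F$, $Q$, ${\cal K}$ be as in Theorem \ref{thmexcess}. There are $\vartheta\in(0,1)$ and $\ve_0,C_1>0$ such that the following holds. Let $V$ be minimizing in $B_r(y)$, with $\theta\ge Q$ a.e.\ and $\mu(B_r(y))\le(Q+\frac12)\omega_mr^m$. If $(y,A_0)\in{\cal K}$ and $E=E(y,r,A_0)\le\ve_0$, then there exists $A_1$ with
$$
|A_1-A_0|\le C_1\sqrt E,\qquad E(y,\vartheta r,A_1)\le\tfrac12E.
$$
If $F=|A|^p$ and $A=0$ a.e.\ on $\{\theta=Q\}$, then the same holds with $\Phi(t)=t^p$ and $A_0=A_1=0$.
\end{lemma}

{\em Proof. }The constants $\vartheta$ and $C_1$ are determined below. Suppose there is a sequence of counterexamples with $E=\ve^2\to0$. We omit the index and pass to subsequences freely. Note that $r\le r^\gamma\le\ve^4$.

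Rescale $B_r(y)$ to $B_1$. From now on $A$ is the rescaled curvature and $Z=A/r$ is the original one. We write $F(x,P,Z)$ in place of $F(y+rx,P,Z)$. Then
$$
\int\Phi(|Z-A_0|)\,d\mu\le\ve^2,\qquad\int(1+|Z|^p)\,d\mu\le C.
$$
By (B) and (C), the varifolds converge to a sum of planes with multiplicities at least $Q$. Choose $c_0>0$ with $(Q+1)(1-c_0^2)^{m/2}>Q+\frac12$. In $B_{c_0}$ the limit is then either zero or a single plane with multiplicity $Q$.

Proposition \ref{propreplace} will be used on fixed smaller balls, with $\kappa=r$ and $\delta=r\ve$ up to the corresponding dilation. Observe that $\Phi_r(|A|)=r^p\Phi(|Z|)$, and that $\Phi_r(r\ve)$ is comparable to $r^p\ve^2$.

\medskip
{\bf Step 1: }{\em Comparison.} For $Z_0$ in a compact subset of ${\cal R}$ put
$$
F_0(x,P,Z)=F(x,P,Z)-F(x,P,Z_0)-D_AF(x,P,Z_0)(Z-Z_0).
$$
Convexity and (\ref{F1}) give $|D_AF|\le C(1+|Z|^{p-1})$. Using this and (\ref{F1}) far from $Z_0$, Taylor's formula near $Z_0$, and (\ref{F2}), we obtain
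\begin{equation}\label{taylor}
\begin{gathered}
c\,\Phi(|Z-Z_0|)\le F_0\le C\,\Phi(|Z-Z_0|),\\
|D_AF_0-D_A^2F(x,P,Z_0)(Z-Z_0)|\le C\,\Phi(|Z-Z_0|).
\end{gathered}
\end{equation}
Let $V'$ be a deformation in $O\subset B_1$ with $\int_O\Phi(|Z'|)\,d\mu'\le C$. Assume that $\int_O|P-T_*|\,d\mu\le Cr$ for some plane $T_*$. We claim that
\begin{equation}\label{compare}
\int_OF_0\,d\mu\le\int_OF_0\,d\mu'+Cr^\gamma.
\end{equation}
By (\ref{same}) we have $|\mu'(O)-\mu(O)|\le Cr$ and $\int_O|P'-T_*|\,d\mu'\le Cr$. H\"older's inequality gives, for both varifolds,
$$
\int_O(r+|P-T_*|)(1+|Z|)\,d\mu\le Cr^\gamma.
$$
So the coefficients of $F-F_0$, which is affine in $Z$, can be frozen at $(0,T_*)$ with an error $O(r^\gamma)$. Now use (\ref{div}) for both varifolds, with $f=P-T_*$ and $X$ constant where they differ. This shows that $\int_OB\,d\mu$ and $\int_OB'\,d\mu'$ differ by $O(r^{1+\gamma})$. Since $A=T_*^\perp B(\cdot,T_*\cdot)+O(|P-T_*||A|)$, the integrals of $Z$ and $Z'$ differ by $O(r^\gamma)$. Thus (\ref{compare}) follows from minimality.

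\medskip
{\bf Step 2: }{\em The empty case.} Let $C_2=8\sqrt n/(\eta\eta_0)$, and assume $C_2\vartheta\le c_0/4$. Suppose the limit vanishes in $B_{C_2\vartheta}$. For $\rho=\eta C_2\vartheta/2$, inequality (\ref{empty}) with $\kappa=0$ gives $\mu(B_\rho)\le Cr$. Hence $\int_{B_\rho}\Phi(|Z|)\,d\mu\le C\ve^2$. Proposition \ref{propreplace} yields a deformation in a set $B_\vartheta\subset O\subset B_\rho$ with $\int_O\Phi(|Z'|)\,d\mu'=o(\ve^2)$. By (\ref{same}) we have $\mu'(O)\le Cr$. Now (\ref{compare}) with $Z_0=A_0$ gives
$$
\int_{B_\vartheta}\Phi(|Z-A_0|)\,d\mu=o(\ve^2).
$$
If $\vartheta^{\gamma/2}\le\frac14$, the assertion holds with $A_1=A_0$, a contradiction.

\medskip
{\bf Step 3: }{\em Linearization.} We may therefore assume that the limit in $B_{c_0}$ is a plane $b+T$ with multiplicity $Q$, where $|b|\le C_2\vartheta$. From here on, constants in front of the leading terms do not depend on $\vartheta$. By (\ref{poinc}) with $\kappa=0$, there are planes $T_*\to T$ with $\int_{B_\rho(b)}|P-T_*|\,d\mu\le Cr$, where now $\rho=\eta c_0/2$.

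Let $A_*$ be the orthogonal projection of $A_0$ onto the symmetric bilinear maps $T_*\times T_*\to T_*^\perp$. The same projection changes $Z$ by at most $C|P-T_*||Z|$. Thus $|Z-A_*|\le C(|Z-A_0|+|P-T_*|)$, and it follows that
$$
\int_{B_\rho(b)}\Phi(|Z-A_*|)\,d\mu\le C\ve^2,\qquad|A_*-A_0|\le C\ve.
$$
Let $W$ be the image of $V$ under the diffeomorphism $\Xi(x)=x-\frac r2A_*(x,x)$. By (\ref{forward}),
\begin{equation}\label{parabola}
A_W/r=Z-A_*+O\big(r+r|Z|+|P-T_*|\big),\qquad P_W=P+O(r).
\end{equation}
Hence Proposition \ref{propreplace} applies to $W$ on $B_{\rho/2}(b)$. It gives a function $u$ on a disk of fixed radius about $b$, with $\|D^2u\|_{L^1}\le C$ and
$$
\ve^{-1}(Z-A_*)\,\mu\to Q\,D^2u\;{\cal H}^m\llcorner(b+T).
$$

Let $\varphi$ be a $T^\perp$-valued test function on this disk. Extend it to a vector field $X$ supported in the ball with the same center and radius. For $|s|\le1$ let $V'$ be the image of $V$ under ${\rm id}+s\ve rX$. With $Y=P^\perp D^2X(P\cdot,P\cdot)$ we have
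$$
Z'=Z+s\ve Y+O(r+r|Z|),\qquad P'=P+O(r),\qquad J=1+O(r).
$$
We use (\ref{compare}) with $Z_0=A_*$, then the convexity of $F_0$, and then (\ref{taylor}):
\begin{align*}
0&\le\int\big(F_0(x,P,Z+s\ve Y)-F_0(x,P,Z)\big)\,d\mu+Cr^\gamma\\
&\le s\ve\int D_AF_0(x,P,Z+s\ve Y)\,Y\,d\mu+Cr^\gamma\\
&\le s\ve\int D_A^2F(x,P,A_*)(Z-A_*,Y)\,d\mu+C_\varphi s^2\ve^2+o(\ve^2).
\end{align*}
Divide by $\ve^2$ and pass to the limit. This is allowed since $(Z-A_*)/\ve$ is bounded in $L^{p_-}$ and $P\to T$ in measure. Letting $s\to0$ from both sides, we find
$$
\int{\cal A}(D^2u,D^2\varphi)\,d{\cal H}^m=0,\qquad\mbox{where }{\cal A}=\lim D_A^2F(0,T,A_*).
$$
The form ${\cal A}$ is constant and satisfies $c\le{\cal A}\le C$. So $u$ is smooth, and $|D^2u|+|D^3u|\le C$ on the disk of half the radius.

\medskip
{\bf Step 4: }{\em Conclusion.} Put $A_1=A_*+\ve D^2u(b)$. Then $|A_1-A_0|\le C_1\ve$, which fixes $C_1$. For small $\vartheta$, let $W'$ be given by Proposition \ref{propreplace}(2), and let $V'=(\Xi^{-1})_\sharp W'$. We can arrange that $V'$ is a deformation in a set $O$ with $B_\vartheta\subset O\subset B_{C\vartheta}(b)$. By (\ref{same}), applied to $W$ and $W'$, we have $\mu'(O)\le C\vartheta^m$ and $\int_O|P'-T_*|\,d\mu'\le Cr$. Relation (\ref{parabola}) also holds for $V'$ and $W'$. Hence
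$$
\int_O\Phi(|Z'-A_1|)\,d\mu'\le C\vartheta^{m+2}\ve^2+o(\ve^2).
$$
By (\ref{compare}) with $Z_0=A_1$, the same bound holds for $V$. Thus
$$
E(y,\vartheta r,A_1)\le\big(C\vartheta^2+\vartheta^{\gamma/2}+o(1)\big)\ve^2,
$$
which is a contradiction for small $\vartheta$.

\medskip
{\bf Step 5: }{\em The degenerate case.} For the last claim write $E=\ve^p$. We apply Proposition \ref{propreplace} to $V$ itself, with $\kappa=0$ and $\delta=r\ve$, on the balls used in Steps 2 and 3.

For $x\in B_{c_0/2}$ and $R=c_0/4$ we eventually have $\mu(B_R(x))\le(Q+\frac12)\omega_mR^m$. If $\theta(x)\ge Q+1$, then by (\ref{mono}) the mean of $|H|$ over some $B_s(x)$, $s\le R$, is at least $c$. The Besicovitch theorem gives
$$
\mu(B_{c_0/2}\cap\{\theta>Q\})\le C\int|H|\,d\mu\to0.
$$
Since $Z=0$ a.e.\ on $\{\theta=Q\}$, H\"older's inequality shows $D^2u=0$. Proposition \ref{propreplace}(2) and minimality now give $\int_{B_\vartheta}|Z|^p\,d\mu=o(\ve^p)$, again a contradiction. \kasten

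{\em Proof of Theorem \ref{thmexcess}. }Let $y\in B_{cr}(a)$ and $r_j=\vartheta^j(1-c)r$. For small $c$, the mass ratio of $B_{r_0}(y)$ is at most $Q+\frac14$. Moreover $E_0=E(y,r_0,A_0)$ tends to zero with $\ve$. We iterate Lemma \ref{lemdecay} for a compact neighborhood of ${\cal K}$, and obtain $A_j$ with
$$
E(y,r_j,A_j)\le2^{-j}E_0,\qquad|A_{j+1}-A_j|\le C_1(2^{-j}E_0)^{1/2}.
$$
The hypotheses persist for small $\ve$. Indeed $|A_j-A_0|\le C\sqrt{E_0}$. Also the bounds up to step $j$ give $\int_{B_s(y)}|H|\,d\mu\le Cs^m$ for $r_{j+1}\le s\le r_0$. By (\ref{mono}), the next mass ratio is then at most $Q+\frac14+Cr\le Q+\frac12$.

Thus the $A_j$ converge to a bounded limit $\bar A(y)$, and for some $\alpha>0$
$$
\int_{B_s(y)}|A-\bar A(y)|\,d\mu\le Cs^{m+\alpha}\quad\mbox{for all }s\le r_0.
$$
So $A=\bar A$ a.e., and $A$ is bounded. By (\ref{mono}), $\mu(B_s(y))\ge cs^m$ at points of the support. Comparing the balls around two such points shows that $\bar A$ is locally H\"older continuous on the support.

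By (C), tangent cones are sums of planes with multiplicities at least $Q$. Hence the density equals $Q$ at every point of the support. Allard's theorem \cite{All72}, applied to $V/Q$, shows that $V$ is locally $Q$ times the graph of a $C^1$ function $v$. As $H$ is bounded, $v\in W^{2,2}$. By (A) its second derivatives are expressed through $\bar A$, so $v\in C^{2,\alpha}$. The Euler--Lagrange equation for $v$ is a strongly elliptic fourth order system in divergence form, with smooth data near the $2$-jet of $v$. Difference quotients and Schauder estimates give $v\in C^\infty$. If $F$ is analytic, then so is $v$, see \cite[Chapter 6]{Mor66}. \kasten

{\em Proof of Theorem \ref{thmdense}. }Openness is clear. Let $O\subset U$ be an open set meeting $\spt\mu$, and let $Q$ be the essential minimum of $\theta$ on $O$. At a.e.\ $a\in O\cap\{\theta=Q\}$ the density is $Q$ and
$$
r^{-m}\int_{B_r(a)}|A-A(a)|^p\,d\mu\to0.
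$$
If $A(a)\in{\cal R}$ for one such point, then $a$ is regular by Theorem \ref{thmexcess}. Otherwise $F=|A|^p$, and $A=0$ a.e.\ on $O\cap\{\theta=Q\}$. We then repeat the iteration above using the last claim of Lemma \ref{lemdecay}, and find $A=0$ near $a$. By (C), the point $a$ is regular also in this case. This proves density.

Let $F$ be elliptic. Theorem \ref{thmexcess} with $Q=1$ applies at a.e.\ point with $\theta=1$. It also applies at ${\cal H}^m$-a.e.\ point outside $\{\theta\ge1\}$, since there $r^{-m}\int_{B_r}(1+|A|^p)\,d\mu\to0$. This proves the second claim.

Finally let $F=|A|^2$. By the density theorems in \cite[\S3]{Sim84}, we have $r^{2-m}\int_{B_r(a)}|A|^2\,d\mu\to0$ outside an ${\cal H}^{m-2}$-null set. Suppose such a point has lower density less than $2$. Then some blowup is a sum of planes, of which at most one, counted with multiplicity, contains the origin. So the mass ratio is at most $\frac98$ for arbitrarily small $r$. Minimality is invariant under translations and dilations. Rescaling $B_r(a)$ to $B_\ve(0)$, we can apply Theorem \ref{thmexcess} with $Q=1$ and $A_0=0$. \kasten

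\section{Surfaces with Orthogonal Boundary}

In this section $m=p=2$ and $x^\perp=P^\perp x$. Let $\nu$ be the interior unit normal of $\partial\Omega$. Following \cite{KM22}, a varifold supported in $\overline\Omega$ has orthogonal boundary if the left hand side of (\ref{hut}) equals
$$
-\int\langle\nu(x),\phi(x,P)\rangle\,d\Gamma(x,P),
$$
for a Radon measure $\Gamma$ on $\{(x,P):x\in\partial\Omega,\ \nu(x)\in P\}$.

Near $\partial\Omega$ we use normal coordinates. They are of class $C^2$ and map $\overline\Omega$ to $\HH=\{x_n\ge0\}$. By Lemma \ref{lemtransform} they preserve the orthogonality condition. So does any $C^2$ diffeomorphism which preserves $\HH$ and commutes with the reflection across $\partial\HH$. The sum of $V$ and its mirror image satisfies (\ref{hut}), because the boundary terms cancel. The results of Section 2 are always applied to this double.

We treat two situations together: balls centered at $0\in\partial\HH$, and interior balls, again centered at $0$. In the second situation there is no chart, no doubling and no constraint.

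\medskip
{\em Proof of Theorem \ref{thmboundary}. }Simon's monotonicity formula, see \cite{Sim93} and \cite[Appendix A]{KS04}, gives
\begin{equation}\label{simon}
\sup_{r\le r_0}\frac{\mu(B_r)}{r^2}+\int_{B_{r_0}}\frac{|x^\perp|^2}{|x|^4}\,d\mu
\le C\Big(\frac{\mu(B_{r_0})}{r_0^2}+\int_{B_{r_0}}|H|^2\,d\mu\Big).
\end{equation}
Using this with arbitrary centers in finitely many charts, we see that all mass ratios of $V$ are bounded. Hence the right hand side is bounded, uniformly in the center and in $r_0$. We take $r_0\le1$ small compared with the diameter of $\spt\mu$, so that all competitors below are nonzero.

Put $r_j=20^{-j}r_0$ and
$$
b_j=\int_{B_{r_j}\setminus B_{r_{j+1}}}\Big(|A|^2+\frac{|x^\perp|^2}{|x|^4}\Big)\,d\mu+20^{-2j}.
$$
Call $j$ good if $b_j\le\ve_1$, for a small fixed $\ve_1$. Since $\sum b_j\le C$, the number of bad indices is bounded.

Let $V'$ be a competitor which differs from $V$ only in a compact subset of $B_r$. Minimality, (\ref{forward}) and (\ref{same}) give, in the chart,
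$$
\int_{B_r}|A|^2\,d\mu\le C\int_{B_r}|A'|^2\,d\mu'+Cr^2.
$$
Lemma \ref{lemfill} below therefore implies
\begin{equation}\label{fill}
\int_{B_{r_j}}|A|^2\,d\mu\le Cb_j\quad\mbox{for good }j.
\end{equation}
If $i<l$ and all of $i,\dots,l$ are good, then Lemma \ref{lemhardy} and (\ref{fill}) yield $\sum_{j=i}^lb_j\le C(b_i+b_l)$. In other words,
$$
\sum_{j=i+1}^{l-1}b_j\le\Big(1-\frac1C\Big)\sum_{j=i}^lb_j.
$$
Among $0,\dots,J$ there are at least $cJ-1$ consecutive good indices. By iteration, an index $j$ in their middle has $b_j\le Ce^{-cJ}$. With (\ref{fill}) we conclude that for some $\beta\in(0,1]$
$$
\int_{B_r}|A|^2\,d\mu\le C(r/r_0)^{2\beta}\quad\mbox{for }r\le r_0.
$$

For centers on $\partial\Omega$, or at a fixed distance from it, $r_0$ can be taken uniform. Let $x$ have small distance $d$ from $\partial\Omega$. If $r\le d^2$, we use the interior estimate with $r_0=d$. If $d^2\le r\le1$, then $B_r(x)$ lies in a ball of radius $2\sqrt r$ centered on $\partial\Omega$. In both cases $\int_{B_r(x)}|A|^2\,d\mu\le Cr^\beta$. Together with Lemma \ref{lemmorrey} this proves (1).

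The first claim in (2) follows from Theorem \ref{thmdense} and its proof. By (1), the fiber of $\spt V$ over $x\in\Omega$ consists of finitely many planes $T_l$. Near $x$ we thus have $V=\sum V_l$, where the tangent planes of $V_l$ tend to $T_l$ at $x$. Multiplying test functions by a cutoff in $P$ shows that each $V_l$ satisfies (\ref{hut}). The energy is additive by (A), so each $V_l$ is minimizing. Its tangent cones at $x$ are multiples of $T_l$, so under the assumption in (2) its density is at most one. By Theorem \ref{thmdense} with $m=2$, it is regular at $x$. The Euler--Lagrange equation is the Willmore equation, by the Gau{\ss}--Bonnet theorem. \kasten

\begin{lemma}[filling a ball]\label{lemfill}
Given $\Lambda$, there are $\ve_0>0$ and $C<\infty$ with the following property. Let $V$ be an integral varifold in $B_{20}$ with $A\in L^2$, in one of the two situations above. Assume ${\bf M}(V)\le\Lambda$ and
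$$
\int_{B_{20}\setminus B_1}\xi^2\,d\mu\le\ve,\qquad\mbox{where }\xi=|A|+|x^\perp|,\quad0<\ve\le\ve_0.
$$
Then there is a varifold of the same kind which agrees with $V$ outside $B_{16}$ and has $\int_{B_{20}}|A|^2\,d\mu\le C\ve$.
\end{lemma}

{\em Proof. }{\bf Step 1: }{\em Creating a conical shell.} Fix an odd $C^2$ function $\psi_0$ with $\psi_0=0$ on $[0,3]$, $\psi_0'>0$ on $(3,\infty)$, $\psi_0(s)=(s-3)^3$ just to the right of $3$, and $\psi_0(s)=s$ for $s\ge4$. Let $\psi(s)=\tau s+(1-\tau)\psi_0(s)$, where $0<\tau\le\frac12$. For $t\in[9,11]$ and $a\perp e_n$ with $|a|\le\frac1{100}$, put
$$
\rho(x)=|x|+\langle a,x\rangle,\qquad\Pi(x)=\lambda(x)x,\qquad\lambda=\frac{t+\psi(\rho-t)}\rho.
$$
This diffeomorphism preserves rays and commutes with the reflection. It is the identity where $|\rho-t|\ge4$, and it is bounded in $C^2$. Let $V'=(\Pi^{-1})_\sharp V$.

At $x'=\Pi^{-1}(x)$, the map $M=D\Pi$ multiplies $\ker d\rho$ by $\lambda$ and multiplies $x'$ by $\psi'$. Hence
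$$
\det M\ge c\,\psi',\qquad\sigma\ge c\,(\psi'+|P\,D\rho(x)|).
$$
For $v\in P'$ we have $\lambda v+(\partial_v\lambda)x'\in P$, so $|P^\perp v|\le C|x^\perp||v|$. It follows that $|P^\perp D^2\Pi|\le C|x^\perp|$ on $P'\times P'$. Thus (\ref{backward}) gives
\begin{equation}\label{cone}
|A'|^2J\le\frac{C\xi^2}{\sigma\psi'},\qquad
(1+|A'|)J\le\frac{C(1+|A|)}{\psi'},\qquad
|x'^\perp|\le\frac{C\psi'}\sigma.
\end{equation}
The last bound holds because $\sigma|x'^\perp|\le|P^\perp Mx'|$.

Consider first the region $3<|s|<4$, where $s=\rho(x')-t$. For fixed $x$ and $a$ we have $t=\rho(x)-\psi(s)$. Moreover $P$ contains a unit vector orthogonal to $e_n$. The integral of $(\sigma\psi')^{-1}$ over the corresponding parameters $(a,t)$ is therefore at most
$$
C\int_3^4\int\frac{da}{\psi'(s)+|P(x/|x|+a)|}\,ds\le C\int_3^4(1+|\log\psi_0'|)\,ds\le C.
$$
So the energy of $V'$ in this region has average at most $C\ve$.

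For the region $|s|\le3$ we introduce the set
$$
N=\{x:4\le|x|\le16,\ |x^\perp|>|x|/2\}.
$$
Apply (\ref{point}) with $f=\min(|x^\perp|,1)$, $R=1$, $\alpha=\frac12$ and $\delta^2=\sqrt\ve$. For small $\ve_0$ it shows that (\ref{morrey}) fails at a.e.\ point of $N$. By Vitali's lemma, almost all of $N$ is covered by balls whose radii have sum at most $C\sqrt\ve$. So $\rho_*\big((1+|A|)\mu\llcorner N\big)$ is concentrated on a set of length at most $C\sqrt\ve$.

Consequently we can fix $(a,t)$ and a sequence $\tau\to0$ such that
\begin{itemize}
\item the energy of $V'$ in $\{3<|\rho-t|<4\}$ is at most $C\ve$,
\item the measure $\rho_*\big((1+|A|)\mu\llcorner N\big)$ has derivative zero at $t$,
\item the measure $\rho_*(\xi^2\mu)$ has a derivative at $t$, which is at most $C\ve$.
\end{itemize}
In $\{|\rho-t|\le3\}$ we have $\psi'=\tau$. By (\ref{cone}), the image of $N$ has there mass and $L^1$ curvature tending to zero. Outside $N$ we have $\sigma\ge c$. Thus the curvature of $V'$ is the sum of a term bounded in $L^2$ and a term tending to zero in $L^1$. The masses are bounded by (\ref{same}). The boundary measures are locally bounded, as one sees by testing with multiples of $e_n$.

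We can therefore pass to the limit in the defining identity. The limit $V''$ is integral by \cite{All72} and has orthogonal boundary. It satisfies $\int_{B_{20}\setminus B_1}|A''|^2\,d\mu''\le C\ve$. In $\{|\rho-t|<3\}$ we have by (\ref{cone})
$$
x\in P''\ \mbox{ a.e.},\qquad\int_{B_s(y)}|A''|^2\,d\mu''\le C\ve s\ \mbox{ for all balls in this region}.
$$

{\bf Step 2: }{\em Flattening the sheets.} By Lemma \ref{lemmorrey}, the tangent planes of $V''$ in the shell $D=\{t-2<|x|<t+2\}$ lie in finitely many disjoint compact sets $G_l$ of diameter at most $C\sqrt\ve$. Let $V_l$ be the restriction of $V''$ to $D\times G_l$. A cutoff in $P$ shows that $V_l$ has orthogonal boundary in $D$.

Choose $T_l\in G_l$, with $e_n\in T_l$ if $V_l$ has nonzero boundary. Since $x\in P$, we have $|P-T_l|+|T_l^\perp x|\le C\sqrt\ve$ on $\spt V_l$. We compress $V_l$ toward $T_l$ as in (\ref{compress}). Here $\chi_1$ is radial, equal to $1$ for radii in $[t-1,t]$ and supported in $(t-\frac32,t+1)$. The limits for $\tau\to0$ have total energy at most $C\ve$.

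In $\{t-\frac34<|x|<t-\frac14\}$ the limit is supported in $T_l$. By the constancy theorem it equals there $Q_l$ times the plane $T_l$, or $Q_l$ times the half plane $T_l\cap\HH$ if $V_l$ has boundary. We discard the part inside this shell, and continue by $Q_l$ copies of the plane or half plane.

It remains to respect the constraint $\HH$. If $e_n\in T_l$, the compression preserves $x_n$ and commutes with the reflection, so it is admissible. Suppose that $V_l$ has no boundary. If $Q_l=0$, then $V_l$ already vanishes on a shell, and we discard its inner part without compressing. If $Q_l>0$, the projection of $\spt\mu_l$ to $T_l$ contains the circle of radius $t-\frac12$. Since $\spt\mu_l\subset\HH$, this forces $|T_le_n|\le C\sqrt\ve$. We may then repeat the construction with a plane $T_l\subset\partial\HH$, for which the compression preserves $\HH$.

The sum of the modified $V_l$ agrees with $V''$ on $\{t+\frac32<|x|<t+2\}$. Continuing it outward by $V''$ gives the required varifold. \kasten

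\begin{lemma}[Hardy inequality]\label{lemhardy}
If $\ve_1$ is small, $i<l$, and $b_j\le\ve_1$ for $i\le j\le l$, then
$$
\sum_{j=i}^lb_j\le C\Big(b_i+b_l+\int_{B_{r_i}}|A|^2\,d\mu\Big).
$$
\end{lemma}

{\em Proof. }Let $\zeta$ be a cutoff function equal to $1$ for $r_l\le|x|\le r_{i+1}$, supported in $r_l/2\le|x|\le2r_{i+1}$, with $|x||D\zeta|\le C$. Use (\ref{div}) with $f=|x^\perp|^2$ and $X=\zeta|x|^{-4}x$. We have
$$
|\nabla f|\le2|x||x^\perp||A|,\qquad
{\rm div}_P\frac x{|x|^4}=\frac1{|x|^4}\Big(4\frac{|x^\perp|^2}{|x|^2}-2\Big).
$$
With $N=\{|x^\perp|>|x|/2\}$, Young's inequality gives
$$
\int\zeta\,\frac{|x^\perp|^2}{|x|^4}\,d\mu\le C\int\zeta|A|^2\,d\mu+C\int_N\frac\zeta{|x|^2}\,d\mu+C(b_i+b_l).
$$
For $y\in\spt\zeta$ and $R=|y|/2$, consider $g=R^{-2}|x^\perp|^2-\frac18$ on $B_R(y)$. There $g\le9$ and $\mu(\{g>0\})\le C\ve_1R^2$, and $g\ge\frac18$ on $N$. Lemma \ref{lempoincare} yields
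$$
R^{-2}\mu(N\cap B_{\eta R}(y))\le C\int_{B_R(y)}|A|^2\,d\mu.
$$
Summing over a covering with bounded overlap bounds the integral over $N$. \kasten

\section{Appendix}

{\bf Appendix A. }We record how curvature varifolds transform.

\begin{lemma}[transformation]\label{lemtransform}
Let $\Psi$ be a $C^2$ diffeomorphism and let $V$ be an integral curvature varifold. Then so is $V'=\Psi_\sharp V$. We have $P'=D\Psi(P)$ and
\begin{equation}\label{forward}
A'(D\Psi\,v,D\Psi\,w)=P'^\perp\big(D\Psi\,A(v,w)+D^2\Psi(v,w)\big)\quad\mbox{for }v,w\in P.
\end{equation}
Let $\Pi=\Psi^{-1}$, $M=D\Pi$ and $\sigma=\min\{|M^*\nu|:\nu\in P^\perp,\ |\nu|=1\}$. Then
\begin{equation}\label{backward}
|A'|\le\frac C\sigma\Big(|M|^2|A|+|P^\perp D^2\Pi(P'\cdot,P'\cdot)|\Big),\qquad
J\le\frac{\sigma\,|M|^{n-m-1}}{|\det M|}.
\end{equation}
If $\Psi$ maps one domain onto another and preserves the normal direction along the boundary, then it preserves the condition of orthogonal boundary.
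\end{lemma}

{\em Proof. }On a $C^2$ submanifold $\Sigma$, formula (\ref{forward}) is classical. The integrand in (\ref{hut}) equals ${\rm div}_\Sigma(P\phi)$, see \cite[Section 2]{KM22}. For tangent fields $Y$ on $\Psi(\Sigma)$ we have
$$
J\,({\rm div}_{\Psi(\Sigma)}Y)\circ\Psi={\rm div}_\Sigma(J\,MY\circ\Psi).
$$
By (A), the left hand side of (\ref{hut}) for $V'$ and $\phi'$ thus equals the one for $V$ and the $C^1$ function $\phi(x,P)=J\,MP'\phi'(\Psi(x),P')$. This proves the first claim. At the boundary, $\nu\in P$ implies $\nu'\in P'$, and $\langle\nu,\phi\rangle$ is a positive multiple of $\langle\nu',\phi'\rangle$. This proves the last claim.

The map $P^\perp M$ has kernel $P'$, and its least singular value on $P'^\perp$ is $\sigma$. Formula (\ref{forward}) for $\Pi$ reads
$$
P^\perp MA'(v,w)=A(Mv,Mw)-P^\perp D^2\Pi(v,w),
$$
which gives the first bound in (\ref{backward}). Finally $J\,|\det M|$ is the product of the $n-m$ singular values of $P^\perp M$ on $P'^\perp$. \kasten

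{\bf Appendix B. }Write $\R^n=\R^d\times\R^{n-d}$, where $d=n-m+j$ and $0\le j<m$. For $P\in G(m,n)$ and linear $L:\R^d\to\R^{n-d}$ put
$$
\sigma_P(L)=\min\{|\nu_y+L^*\nu_z|:\nu=(\nu_y,\nu_z)\in P^\perp,\ |\nu|=1\}.
$$
This number measures the transversality of $P$ to the graph of $L$.

\begin{lemma}[transversality]\label{lemtransversal}
For $0<s<j+1$ and all $P$ we have
$$
\int_{|L|\le R}\sigma_P(L)^{-s}\,dL\le C(n,s,R).
$$
\end{lemma}

{\em Proof. }Fix a unit vector $\nu$. For small $t$, the inequality $|\nu_y+L^*\nu_z|<t$ with $|L|\le R$ forces $|\nu_z|\ge c(R)$. So the set of these $L$ has measure at most $Ct^d$. The unit sphere of $P^\perp$ has a $t$-net with at most $Ct^{-(n-m-1)}$ points. Hence $\{|L|\le R:\sigma_P(L)<t\}$ has measure at most $Ct^{j+1}$, and the claim follows by integration. \kasten

\begin{thebibliography}{Hut86b}
\bibitem[Aie24]{Aie24} N. S. Aiex, A corrected proof of the graphical representation of a class of curvature varifolds by $C^{1,\alpha}$ multiple valued functions, arXiv:2409.11861.
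\bibitem[All72]{All72} W. K. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem[Alm68]{Alm68} F. J. Almgren, Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure, Ann. of Math. 87 (1968).
\bibitem[Bet91]{Bet91} F. Bethuel, The approximation problem for Sobolev maps between two manifolds, Acta Math. 167 (1991).
\bibitem[BZ22]{BZ22} Y. Bi, J. Zhou, Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition, arXiv:2212.03043.
\bibitem[BPV15]{BPV15} P. Bousquet, A. Ponce, J. Van Schaftingen, Strong density for higher order Sobolev spaces into compact manifolds, J. Eur. Math. Soc. 17 (2015).
\bibitem[BL01]{BL01} H. Brezis, Y. Li, Topology and Sobolev spaces, J. Funct. Anal. 183 (2001).
\bibitem[Eva86]{Eva86} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, Arch. Rational Mech. Anal. 95 (1986).
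\bibitem[FF60]{FF60} H. Federer, W. H. Fleming, Normal and integral currents, Ann. of Math. 72 (1960).
\bibitem[Hut86a]{Hut86a} J. E. Hutchinson, Second fundamental form for varifolds and the existence of surfaces minimising curvature, Indiana Univ. Math. J. 35 (1986).
\bibitem[Hut86b]{Hut86b} J. E. Hutchinson, $C^{1,\alpha}$ multiple function regularity and tangent cone behaviour for varifolds with second fundamental form in $L^p$, Proc. Sympos. Pure Math. 44 (1986).
\bibitem[Hut90]{Hut90} J. E. Hutchinson, Poincar\'e--Sobolev and related inequalities for submanifolds of $\R^N$, Pacific J. Math. 145 (1990).
\bibitem[KM22]{KM22} E. Kuwert, M. M\"uller, Curvature varifolds with orthogonal boundary, arXiv preprint (2022).
\bibitem[KS04]{KS04} E. Kuwert, R. Sch\"atzle, Removability of point singularities of Willmore surfaces, Ann. of Math. 160 (2004).
\bibitem[KZ26]{KZ26} E. Kuwert, X. Zhang, Curvature varifolds with given oriented boundary, arXiv:2611.32962.
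\bibitem[Luc88]{Luc88} S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, Indiana Univ. Math. J. 37 (1988).
\bibitem[Man96]{Man96} C. Mantegazza, Curvature varifolds with boundary, J. Differential Geom. 43 (1996).
\bibitem[Men13]{Men13} U. Menne, Second order rectifiability of integral varifolds of locally bounded first variation, J. Geom. Anal. 23 (2013).
\bibitem[Men16]{Men16} U. Menne, Weakly differentiable functions on varifolds, Indiana Univ. Math. J. 65 (2016).
\bibitem[Mon14]{Mon14} A. Mondino, Existence of integral $m$-varifolds minimizing $\int|A|^p$ and $\int|H|^p$, $p>m$, in Riemannian manifolds, Calc. Var. Partial Differential Equations 49 (2014).
\bibitem[Mor66]{Mor66} C. B. Morrey, Multiple Integrals in the Calculus of Variations, Springer, 1966.
\bibitem[Mos01]{Mos01} R. Moser, A generalization of Rellich's theorem and regularity of varifolds minimizing curvature, preprint, MPI Leipzig (2001).
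\bibitem[Riv14]{Riv14} T. Rivi\`ere, Variational principles for immersed surfaces with $L^2$-bounded second fundamental form, J. Reine Angew. Math. 695 (2014).
\bibitem[Sim84]{Sim84} L. Simon, Lectures on Geometric Measure Theory, Proc. Centre Math. Anal. 3, Canberra, 1984.
\bibitem[Sim93]{Sim93} L. Simon, Existence of surfaces minimizing the Willmore functional, Comm. Anal. Geom. 1 (1993).
\end{thebibliography}

\end{document}
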